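# The conjectures of Borcea and Tang–Zhang in high degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a sharp rearrangement inequality between the zeros and critical points of a complex polynomial of sufficiently large degree, and we find all cases of equality. It implies two strengthenings of Sendov's conjecture, Borcea's variance conjecture and the Tang–Zhang conjecture, for every exponent down to the endpoint 1. The degree threshold is independent of the exponent. In every degree $n$ we prove the same inequality up to the factor $1-10/(n-1)$. No computer calculation is used.

## 1. Introduction

Let $p$ be a complex polynomial of degree $n\ge2$, and put $m=n-1$. Let $z_0,\dots,z_m$ be its zeros and $\zeta_1,\dots,\zeta_m$ its critical points, with multiplicity. Fix the zero $a=z_0$. For $0<r,s\le\infty$ define
$$
\sigma_r=\min_{c\in\mathbb C}\Big(\frac1n\sum_k|z_k-c|^r\Big)^{1/r},\qquad
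h_s=\Big(\frac1m\sum_j|a-\zeta_j|^{-s}\Big)^{-1/s}.
$$
Thus $\sigma_\infty$ is the radius of the smallest disk containing the zeros, and $h_\infty=\min_j|a-\zeta_j|$. If $a$ is a multiple zero, then $h_s=0$.

Sendov's conjecture is the inequality $h_\infty\le\sigma_\infty$. Miller [1] measured how much room it leaves, to second order, when $a$ is near the boundary of the disk. Tao [2] proved the conjecture in large degree, and Mazur [3] proved it in all degrees; see also [4]. Two stronger conjectures replace one side of the inequality by an average.

* **Borcea's variance conjecture** [5]: $h_\infty\le\sigma_r$ for every $r\ge1$.
* **The Tang–Zhang conjecture** [6]: $h_s\le\sigma_\infty$ for every $s\ge1$.

Each is strongest at exponent 1. The best previous results reach exponent 2, in all degrees and with computer assistance. Zhang [7] and Bouthat–Fallat [8] proved $h_\infty\le\sigma_2$. Zhang [9] proved $h_2\le\sigma_\infty$, and Tomov [10] gave another proof. The case $r=1$ is known for cubics [5]. To my knowledge, neither conjecture was known in large degree for any exponent below 2.

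We deduce both from one inequality. The *decreasing rearrangement* of a finite list of nonnegative numbers is the nonincreasing step function on $(0,1)$ that takes these values on intervals of equal length. Suppose that $a$ is simple. Let $Z_c$ and $Q$ be the decreasing rearrangements of $(|z_k-c|)_k$ and $(|a-\zeta_j|^{-1})_j$, and put
$$
\mathcal M(c)=\int_0^1 Z_c(t)\,Q(t)\,dt .
$$

**Theorem 1.** *There is an absolute constant $n_0$ with the following property. If $n\ge n_0$, $a$ is a simple zero of $p$, and $c\in\mathbb C$, then*
$$\mathcal M(c)\ge1 .$$
*Equality holds exactly when, up to a constant factor and for some $b\ne a$, either*

1. *$p(z)=(z-b)^n-(a-b)^n$ and $c=b$, or*
2. *$p(z)=(z-a)(z-b)^{n-1}$ and $c$ lies on the segment from $b$ to $(a+b)/2$.*

**Corollary 2.** *Let $n\ge n_0$. Then $h_s\le\sigma_r$ whenever $1/r+1/s\le1$. In particular:*

*(a) Every zero $a$ has a critical point within distance $\sigma_1$. Equality $h_\infty=\sigma_1$ holds exactly for the two forms of $p$ in Theorem 1, with $b=a$ allowed.*

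*(b) If all zeros lie in the closed unit disk, then $\sum_j|a-\zeta_j|^{-1}\ge n-1$. Equality holds exactly when $|a|=1$ and $p$ is a constant multiple of $z^n-a^n$ or $(z-a)(z+a)^{n-1}$.*

*If $1/r+1/s>1$, then $h_s\le\sigma_r$ fails in every sufficiently large degree.*

*Proof.* The case of a multiple zero is trivial. For a simple zero, Hölder's inequality gives $\min_c\mathcal M(c)\le\sigma_r/h_s$. In (b) we also have $\mathcal M(0)\le 1/h_1$. Theorem 1 therefore gives the inequalities and restricts equality to its two families.

In the first family, $h_s=\sigma_1=|a-b|$. In the second, the distances $|a-\zeta_j|$ are $|a-b|/n$ once and $|a-b|$ otherwise, and $\sigma_1=|a-b|/n$. The equality statements follow.

Finally take $p=(z-1)z^{n-1}$ and $a=1$. Then $\sigma_r\le\min(n^{-1/r},1/2)$. The quantity $1/h_s$ is $O(n^{1-1/s})$ for $s\ge1$ and tends to $1$ for $s<1$. This proves the last assertion. ∎

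The proof of Theorem 1 uses compactness and gives no value for $n_0$. I do not settle the conjectures in the remaining degrees. The following explicit bound holds without any threshold.

**Theorem 3.** *For every $n\ge2$, every simple zero $a$ and every $c$,*
$$\mathcal M(c)>1-\frac{10}{n-1}.$$
*Hence $h_\infty\le\frac{n-1}{n-11}\sigma_1$ for $n\ge12$, and $\sum_j|a-\zeta_j|^{-1}>n-11$ when all zeros lie in the closed unit disk.*

**Method.** We integrate $p'$ from $a$ to $c$. Identities (2.3)–(2.5) below come from Mazur and Tao [3, 4]. Identity (2.6) is a variant of the centering arguments in [8, 9, 10]. Those papers bound the integrand through second moments. For the second extremal family, the relevant normalized second moments are unbounded.

Here we use only a first moment, supplied by a theorem of Pereira and Malamud. We apply the same integral identity to a complex product and to a positive product that majorizes it, and then subtract. This proves Theorem 3. Proposition 7 identifies the only way the comparison can be asymptotically tight when the integral is small. Theorem 1 then reduces to two local computations.

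## 2. Preliminaries

Take $p$ monic, $a$ simple and $c=0$, and write $\mathcal M=\mathcal M(0)$. Put
$$
q_j=\frac1{a-\zeta_j},\qquad v_j=aq_j,\qquad w_j=1-v_j=-\zeta_jq_j,\qquad G=m-\sum_j|w_j| ,
$$
ordered so that $|q_1|\ge\dots\ge|q_m|$.

A *coupling* is a nonnegative matrix $(\pi_{jk})$, $1\le j\le m$, $0\le k\le m$, with row sums $1$ and column sums $m/n$. By the Hardy–Littlewood rearrangement inequality, every coupling satisfies
$$
\sum_{j,k}\pi_{jk}|q_j||z_k|\le m\mathcal M. \tag{2.1}
$$
The constant coupling gives
$$
\Big(\frac1n\sum_k|z_k|\Big)\Big(\frac1m\sum_j|q_j|\Big)\le\mathcal M. \tag{2.2}
$$

**Lemma 4** (Pereira [11], Malamud [12]). *There is a coupling $\omega$ with $\zeta_j=\sum_k\omega_{jk}z_k$ for all $j$.*

*Proof.* Let $N=\operatorname{diag}(z_k)$ and $\mathbf e=n^{-1/2}(1,\dots,1)$. By Cramer's rule, the compression of $N$ to $\mathbf e^\perp$ has characteristic polynomial $p(z)\langle(z-N)^{-1}\mathbf e,\mathbf e\rangle=p'(z)/n$. Choose an orthonormal basis $(\mathbf s_j)$ of $\mathbf e^\perp$ in which the compression is triangular with diagonal $(\zeta_j)$. Put $\omega_{jk}=|(\mathbf s_j)_k|^2$. ∎

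In particular, the zeros and the critical points have the same centroid.

**Lemma 5.** *If $\mathcal M\le1$ and $m\ge2$, then $G\ge0$ and*

*(a) $G\ge(|q_1|-|q_m|)(|\zeta_m|-|\zeta_1|)$,*

*(b) $G\ge(|q_1|-|q_2|)\big(\frac mn\max_k|z_k|-|\zeta_1|\big)$,*

*(c) $G\ge|q_m|\big(\frac mn\sum_k|z_k|-\sum_j|\zeta_j|\big)$.*

*Proof.* For (a), apply (2.1) to $\omega$ with rows $1$ and $m$ exchanged.

The weights $\sum_{j\le l}\omega_{jk}$ lie in $[0,m/n]$ and have sum $l$. Therefore
$$\Delta_l:=m\int_0^{l/m}Z_0-\sum_{j\le l}|\zeta_j|\ge0 .$$
Summation by parts, with $q_{m+1}=0$, gives
$$G\ge m\mathcal M-\sum_j|w_j|=\sum_{l=1}^m(|q_l|-|q_{l+1}|)\Delta_l\ge0 .$$
The terms $l=1$ and $l=m$ give (b) and (c). ∎

Define
$$F(t)=\prod_j(1-tv_j)=\frac{p'((1-t)a)}{p'(a)},\qquad S=\sum_jv_j .$$
Subscripts on a product denote omitted factors, as in $F_j$ and $F_{ij}$. Integrals without limits are over $[0,1]$. Since $p(a)=0$ and $p'(a)=n/\prod q_j$, we have
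$$
n\int F=\prod_{k\ne0}(-z_k)\prod_jq_j,\qquad
nF(1)=\sum_{l=0}^m\prod_{k\ne l}(-z_k)\prod_jq_j . \tag{2.3}
$$
These formulas also hold when $a=0$.

The next identities hold for arbitrary complex $v_j$. From $F_j=F+tv_jF_j$ we get
$$-F'=SF+t\sum_jv_j^2F_j, \tag{2.4}$$
and hence
$$1=F(1)+S\int F+\int t\sum_jv_j^2F_j . \tag{2.5}$$
Next,
$$-\big((1-tS/m)F\big)'-\frac{nS}mF=\sum_j(v_j-S/m)F_j=\frac1m\sum_{i<j}(v_j-v_i)(F_j-F_i).$$
Since $F_j-F_i=t(v_j-v_i)F_{ij}$, integration gives
$$1=\Big(1-\frac Sm\Big)F(1)+\frac{nS}m\int F+\frac1m\sum_{i<j}(v_i-v_j)^2\int tF_{ij}. \tag{2.6}$$

## 3. Proof of Theorem 3

Suppose that $\mathcal M\le1-10/m$. Put
$$y_j=|q_j|\sum_k\omega_{jk}|z_k|,\qquad g=m-\sum_jy_j,\qquad \rho_j=1-t+ty_j,\qquad R(t)=\prod_j\rho_j .$$
Then $y_j\ge|w_j|$, so $|1-tv_j|\le\rho_j$ on $[0,1]$. By (2.1), $g\ge10$.

Let $\Gamma$ be the geometric mean of all the $|z_k|$. Weighted AM–GM gives $R(1)\ge\Gamma^m\prod|q_j|$, and (2.2) gives $\Gamma\sum|q_j|\le m$. By (2.3), it follows that $|S\int F|\le R(1)$. Also $|F(1)|\le R(1)$. Applying (2.5) to $F$ and to $R$, we obtain
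$$1\le2R(1)+\int t\sum_j|v_j|^2|F_j|,\qquad 1=R(1)+g\int R+\int t\sum_j(y_j-1)^2R_j .$$
Put $\epsilon_j=\max\{0,\,|v_j|^2-(y_j-1)^2\}$. Subtracting gives
$$g\int R\le R(1)+\int t\sum_j\epsilon_j|F_j| . \tag{3.1}$$

For $t<1$ let $x_j=|1-tv_j|/\rho_j\in[0,1]$. The identity
$$\rho_j^2-|1-tv_j|^2=t(y_j^2-|w_j|^2)+t(1-t)\big(|v_j|^2-(y_j-1)^2\big)$$
shows that
$$1-x_j^2\ge t(1-t)\epsilon_j/\rho_j^2 . \tag{3.2}$$

Let $\beta=\max\{0,\max_jy_j-1\}$. Each function $\rho_je^{-t(y_j-1)}$ is nonincreasing, so
$$R(t)=(1+\beta t)e^{-(g+\beta)t}H(t) \tag{3.3}$$
with $H$ nonnegative and nonincreasing. Since $g\ge1$, the functions $R$ and $R_j$ are also nonincreasing. Put $I=\int_0^{2/3}R$.

**The range $t\le2/3$.** We have
$$\sum_j(1-x_j^2)\prod_{i\ne j}x_i\le1-\prod_jx_j^2 .$$
This follows by induction from $x(1-y^2)+y(1-x^2)=(x+y)(1-xy)\le1-x^2y^2$ for $x,y\in[0,1]$. By (3.2), the last integrand in (3.1) is therefore at most $3(1+\beta t)R$.

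For $\beta>0$, the mean of $\beta t$ with respect to the weight $(1+\beta t)e^{-\beta t}$ on $[0,\infty)$ is $3/2$. Multiplying the weight by a nonincreasing function cannot increase this mean. By (3.3), this range contributes at most $\frac{15}2I$. The same bound is immediate if $\beta=0$.

**The range $t\ge2/3$.** Here $R_j(t)\le R_j(2/3)\le3R(2/3)$. Put $\epsilon=\sum\epsilon_j$. By (3.2),
$$\prod_{i\ne j}x_i\le\exp\Big(\frac12-\frac12\sum_i(1-x_i^2)\Big)\le\sqrt e\,\exp\Big(-\frac{(1-t)\epsilon}{3(1+\beta)^2}\Big).$$
This range thus contributes at most $9\sqrt e\,(1+\beta)^2R(2/3)$.

Since $9\sqrt e<15$, inequality (3.1) becomes
$$gI\le\tfrac{15}2I+16(1+\beta)^2R(2/3).$$
By (3.3),
$$\frac{R(2/3)}I\le\frac{(1+2\beta/3)(g+\beta)}{e^{2(g+\beta)/3}-1}.$$
Dividing by $gI$ and using $g\ge10$, we get
$$1\le\frac34+\frac{16}{e^{20/3}-1}\,(1+\beta)^2\Big(1+\frac{2\beta}3\Big)\Big(1+\frac\beta{10}\Big)e^{-2\beta/3}.$$
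Now use
$$1+\beta\le5e^{(\beta-4)/5},\qquad 1+2\beta/3\le4e^{\beta/6-3/4},\qquad 1+\beta/10\le e^{\beta/10}.$$
The factor depending on $\beta$ is at most $100e^{-47/20}<10$. As $e^{20/3}-1>780$, we obtain $1\le 3/4+160/780<1$, a contradiction. ∎

## 4. Products whose integral is small

In this section $w_1,\dots,w_m$ are arbitrary complex numbers with $G=m-\sum|w_j|\ge0$. Define $v_j=1-w_j$, $F$ and $S$ as before. Put
$$b_j=|w_j|-1,\qquad d_j=|w_j|-\operatorname{Re}w_j,\qquad P(t)=\prod_j(1+tb_j),$$
$$B=G+\Big(\sum b_j^2\Big)^{1/2},\qquad D=\sum d_j,\qquad L=B+D,\qquad K=\sum|v_j|^2 .$$
Then
$$|v_j|^2=b_j^2+2d_j,\qquad \operatorname{Re}v_j=d_j-b_j,\qquad \operatorname{Re}S=G+D. \tag{4.1}$$
In particular, $K\le B^2+2D$ and $L\le2\sum|v_j|$.

The letters $C$ and $\kappa$ denote positive constants that may change from line to line. They are absolute in Lemma 6. When we consider a sequence, we suppress its index. Constants may then depend on the sequence, but all estimates are uniform in $j$ and $k$.

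**Lemma 6.** *Let $\Omega$ be a set of at most two indices. For $0\le t\le1$,*
$$|F_\Omega(t)|\le P_\Omega(t)\le Ce^{-\kappa Bt},\qquad
|F_\Omega(t)|\le\frac{C(1+Bt)^8P_\Omega(t)}{(1+t(1-t)D)^4}. \tag{4.2}$$
*Consequently*
$$|F_\Omega(t)|\le\frac C{(1+Lt)^4}\quad(t\le\tfrac12),\qquad
\int_{1/2}^1|F_\Omega|\le\frac{Ce^{-\kappa B}}{1+D}. \tag{4.3}$$

*Proof.* Put $\chi(x)=\frac14\min(x^2,|x|)$. For $x\ge-1$,
$$1+x\le e^{x-\chi(x)},\qquad 1\le e^{2+x-\chi(x)}. \tag{4.4}$$
Take $x=tb_j$, using the first inequality for $j\notin\Omega$ and the second for $j\in\Omega$. We have $\sum b_j=-G$ and $4\sum\chi(tb_j)\ge t(\sum b_j^2)^{1/2}-1$. This gives the bound on $P_\Omega$.

Next, $|1-tv_j|^2=(1+tb_j)^2-2t(1-t)d_j$. For $t<1$ it follows that
$$|1-tv_j|\le(1+tb_j)e^{-\tau_j},\qquad \tau_j=\frac{t(1-t)d_j}{(1+tb_j)^2}\in[0,\tfrac12].$$
Hence $|F_\Omega|\le P_\Omega$ and
$$|F_\Omega|\le eP_\Omega\exp\Big(-\frac{t(1-t)D}{(1+Bt)^2}\Big).$$
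The inequality $e^{-y}\le C(1+y)^{-4}$ finishes the proof of (4.2), and (4.3) follows. ∎

**Proposition 7.** *Consider a sequence of such lists for which*
$$L\to\infty,\qquad F(1)\to0,\qquad (L+|S|)\int F\to0 .$$
*After passing to a subsequence and relabeling, $\lambda:=|v_1|\to\infty$ and*
$$\frac{v_1}\lambda\to1,\qquad \frac1\lambda\sum_{j\ge2}v_j\to1,\qquad \sum_{j\ge2}|v_j|^2=o(\lambda^2). \tag{4.5}$$
*If in addition $\lambda^2\int F\to0$, then*
$$G+\sum_{j\ge2}d_j=O(1). \tag{4.6}$$

*Proof.* We pass to subsequences freely.

**Step 1: the interval $[1/2,1]$ is negligible.** We claim that
$$\int_{1/2}^1\Big(L|F|+\sum_j|v_j|^2|F_j|\Big)\to0. \tag{4.7}$$
Since $L+K\le C(1+B)^2(1+D)$, this follows from (4.3) if $B\to\infty$.

Suppose that $B$ is bounded. Then $D\to\infty$ and $L+K=O(D)$. At most $4B^2$ indices have $|w_j|<1/2$, and they contribute $O(1/D)$ by (4.3). For the other indices, $P_j\le2P$.

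Identity (2.4), applied to $P$, shows that $P'$ is bounded. Thus $P(t)\le|F(1)|+C(1-t)$. By (4.2), the rest of (4.7) is at most
$$CD\int_{1/2}^1\frac{|F(1)|+(1-t)}{(1+(1-t)D)^4}\,dt\le C\big(|F(1)|+1/D\big)\to0 .$$

**Step 2: passage to a limit.** Define
$$\phi(s)=F(s/L),\qquad \Phi(s)=L^{-2}\sum_jv_j^2F_j(s/L),$$
$$\psi(s)=P(s/L),\qquad \Psi(s)=L^{-2}\sum_j|v_j|^2P_j(s/L).$$
On $[0,L/2]$ we have $|\phi|+|\Phi|\le C(1+s)^{-4}$. By (2.5), (4.7) and the hypotheses,
$$\int_0^{L/2}\phi\,ds\to0,\qquad\int_0^{L/2}s\Phi\,ds\to1. \tag{4.8}$$

Let $\theta=\operatorname{Im}S/L$. The inequality $|(1-x)e^x|\le e^{|x|^2/2}$ shows that $e^{i\theta s}\phi$, $e^{i\theta s}\Phi$, $\psi$ and $\Psi$ are uniformly bounded on compact subsets of $\mathbb C$. By Montel's theorem, we may assume that they converge locally uniformly.

If $|\theta|\to\infty$, dominated convergence and the Riemann–Lebesgue lemma show that the second integral in (4.8) tends to $0$, which is false. We may therefore assume that $\theta$ converges. Then $\phi,\Phi,\psi,\Psi$ have entire limits, denoted by a subscript $\infty$, and
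$$\int_0^\infty\phi_\infty\,ds=0,\qquad\int_0^\infty s\Phi_\infty\,ds=1 .$$

Identity (2.5) for $P$ gives $\int t\sum b_j^2P_j\le1$. Also $\sum(|v_j|^2-b_j^2)=2D=o(L^2)$. Hence $\int_0^\infty s\Psi_\infty\,ds\le1$. But $|\Phi_\infty|\le\Psi_\infty$ on $[0,\infty)$. It follows that
$$\Phi_\infty=\Psi_\infty\not\equiv0 .$$
In particular $K\ge\kappa L^2$.

**Step 3: comparison at $s=0$.** Equality of the values at $0$ gives
$$\sum_j(\operatorname{Im}v_j)^2=o(L^2),\qquad\text{hence}\qquad\sum_j\big|v_j^2-|v_j|^2\big|=o(L^2).$$
Equality of the derivatives at $0$ now gives $\sum_j|v_j|^2(S-v_j-G-b_j)=o(L^3)$. Taking imaginary and real parts and using (4.1), we find
$$\operatorname{Im}S=o(L),\qquad\sum_j|v_j|^2(D-d_j)=o(L^3). \tag{4.9}$$

Suppose that $D=o(L)$. Since $v_j+b_j=d_j+i\operatorname{Im}v_j$, we get $\sum(v_j+b_j)=o(L)$ and $\sum|v_j+b_j|^2=o(L^2)$. Thus $\sum v_j^l-\sum(-b_j)^l=o(L^l)$ for every fixed $l\ge1$. Newton's identities give $\phi_\infty=\psi_\infty$. This is impossible, because $\psi_\infty\ge0$ on $[0,\infty)$ and $\psi_\infty(0)=1$, while $\phi_\infty$ has integral zero.

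So we may assume that $D\ge\kappa L$. Relabel so that $d_1=\max d_j$. By (4.9), $D-d_1=o(L)$. For $j\ge2$ we then have $D-d_j\ge d_1\ge\kappa L$, and (4.9) gives $\sum_{j\ge2}|v_j|^2=o(L^2)$. Hence $\lambda\asymp L$.

Since $\operatorname{Im}v_1=o(L)$ and $\kappa L\le d_1\le|v_1|+\operatorname{Re}v_1$, we have $v_1/\lambda\to1$. Therefore $\phi_\infty(s)=(1-\alpha s)e^{-\beta s}$, where $\alpha=\lim v_1/L>0$ and $\beta=\lim L^{-1}\sum_{j\ge2}v_j$ is real. The decay of $\phi_\infty$ forces $\beta>0$, and its vanishing integral forces $\alpha=\beta$. This proves (4.5).

**Step 4: proof of (4.6).** Put $S'=\sum_{j\ge2}v_j$ and $D'=\sum_{j\ge2}d_j$. Apply (2.4) to $F_1$, multiply by $t$ and integrate. Using $F=(1-tv_1)F_1$, we obtain
$$(v_1-S')\int tF_1=F_1(1)-\int F+\sum_{j\ge2}v_j^2\int t^2F_{1j}.$$
Since $B\ge\lambda-2$, both $|F_1|$ and $|F_{1j}|$ are at most $Ce^{-\kappa\lambda t}$. By (4.5), $F_1(s/\lambda)$ and $F_{1j}(s/\lambda)$ tend to $e^{-s}$, uniformly in $j$. Hence $\lambda^2\int tF_1\to1$ and $\lambda^3\int t^2F_{1j}\to2$. It follows that
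$$v_1-S'=\frac2\lambda\sum_{j\ge2}(1+o(1))v_j^2+o(1).$$
For $j\ge2$,
$$\operatorname{Re}\big((1+o(1))v_j^2\big)\ge-2(\operatorname{Im}v_j)^2\ge-4|w_j|d_j,\qquad |w_j|=o(\lambda).$$
So $\operatorname{Re}(v_1-S')\ge-o(1)(1+D')$. Finally, $|w_1|\ge\operatorname{Re}v_1-1$ gives
$$G+D'=1-|w_1|+\operatorname{Re}S'\le2-\operatorname{Re}(v_1-S')\le2+o(1)(1+D').$$
This proves (4.6). ∎

## 5. Proof of Theorem 1

### 5.1. Reduction

We first check the theorem for the two listed forms of $p$, with $n\ge3$.

For $p=z^n-1$ we have
$$\mathcal M(c)=\frac1n\sum_k|1-c\bar z_k|\ge\frac1n\sum_k\operatorname{Re}(1-c\bar z_k)=1,$$
with equality exactly at $c=0$.

For $p=(z-1)z^{m}$ and $a=1$, the numbers $|q_j|$ are $n,1,\dots,1$. Direct calculation gives $\mathcal M(c)=|1-c|+|c|$ if $|c|\le|1-c|$, and $\mathcal M(c)>|1-c|+|c|$ otherwise. So $\mathcal M(c)\ge1$, with equality exactly for $c\in[0,1/2]$.

It now suffices to take a sequence of pairs $(p,a)$ with $n\to\infty$ and $\min_c\mathcal M(c)\le1$, and to show that some member has one of the two forms. The minimum exists because $\mathcal M(c)$ is continuous and tends to infinity with $|c|$.

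Translate so that the minimum is attained at $c=0$. Rotate and scale so that $a\ge0$ and $\sum|q_j|=m$. By (2.2), $\sum|z_k|\le n$. By Lemma 5, $G\ge0$, so Section 4 applies. Also $am=\sum|v_j|\le2m$, so $a\le2$. Put
$$E^2=\sum_{k=0}^m(|z_k|-1)^2+\sum_{j=1}^m(|q_j|-1)^2 .$$
Apply Lemma 6 at $t=1$ to the lists $(|z_k|)$ and $(|q_j|)$. With (2.3), this gives
$$n\Big|\int F\Big|+|F(1)|\le Ce^{-\kappa E}. \tag{5.1}$$
We may assume that $a$ converges, and that either $E\to\infty$ or $E$ is bounded.

Suppose that $E$ is bounded, and put $\eta=E/\sqrt m$. Then all $z_k$, $q_j$ and $1/q_j$ are bounded. The means of $\big||z_k|^2-1\big|$ and of $\big||q_j|^2-1\big|$ are $O(\eta)$. Let $\gamma$ be the centroid of the zeros. By (2.2), minimality and Cauchy–Schwarz,
$$1-O(\eta)\le\mathcal M(0)\le\mathcal M(\gamma)\le\big(1+O(\eta)-|\gamma|^2\big)^{1/2}(1+O(\eta)).$$
So $\gamma=O(\sqrt\eta)$.

The mean of the $1/q_j$ is $a-\gamma$, and $1/q_j-\bar q_j=(1-|q_j|^2)/q_j$. Hence $\mu:=\frac1m\sum q_j=a+O(\sqrt\eta)$, and
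$$\frac1m\sum_j|w_j|^2=1-a^2+O(\sqrt\eta). \tag{5.2}$$
Now average the identity
$$\prod_{k\ne l}z_k=\bar z_l\prod_kz_k+(1-|z_l|^2)\prod_{k\ne l}z_k$$
over $l$. By (2.3), $F(1)=O(|\gamma|+\eta)$. Together with (5.1), this shows that
$$F(1)\to0\quad\text{whether or not $E$ is bounded.} \tag{5.3}$$

### 5.2. The regular polygon

Suppose that $E$ is bounded and $\lim a>0$. By (5.2), $G\ge\kappa m$. So $\int t|F_{ij}|\le C/m^2$ by Lemma 6. Put
$$V=\frac1m\sum_j|q_j-\mu|^2,\qquad 1-\delta=|\mu|\cdot\prod_{k=0}^m|z_k|\cdot\prod_j|q_j| .$$
Each of the three factors on the right is at most $1$. By (2.3), $1-\delta=|(nS/m)\int F|$. Since $\sum_{i<j}|q_i-q_j|^2=m^2V$, identity (2.6) gives
$$0\le\delta\le CV/m+C|F(1)|. \tag{5.4}$$
Thus $\delta\to0$.

Each of the three factors is at least $1-\delta$, so (4.4) gives $E^2=O(\delta)$. Consequently
$$V\le E^2/m+1-|\mu|^2=O(\delta).$$
Since $|1-a|\le E$, the mean in (5.2) is $O(\delta^{1/4})$. By AM–GM, eventually
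$$|F(1)|\le(C\delta^{1/4})^{m/2}\le\delta^2 .$$
Now (5.4) reads $\delta\le C\delta/m+C\delta^2$, so eventually $\delta=0$. Then every $w_j$ vanishes. Hence all critical points are $0$, and $p=z^n-a^n$.

### 5.3. One dominant critical point

In the remaining case, $E\to\infty$ or $a\to0$. We have $L+|S|\le3am$, so (5.1) gives $(L+|S|)\int F\to0$.

We claim that $L\to\infty$. Otherwise $G$ and $K$ are bounded along a subsequence, and $a\le\sqrt{K/m}\to0$. If all $|v_j|\le1/2$, then $\log|F(1)|\ge-G-\sum b_j^2$, which (5.3) eventually rules out. So $|v_1|>1/2$. This gives $|q_1|>1/(2a)$ and $|\zeta_1|\le3a$. Also $|q_m|\le1$, so $|\zeta_m|\ge1-a$. Lemma 5(a) now gives
$$G\ge\Big(\frac1{2a}-1\Big)(1-4a)\to\infty,$$
a contradiction.

Proposition 7 therefore gives (4.5). The distinguished index has the largest $|v_j|$, in agreement with our ordering. Since $E\ge|q_1|-1\ge\lambda/2-1$, estimate (5.1) gives $\lambda^2\int F\to0$. So (4.6) holds as well.

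**Rescale so that $a=1$.** This changes neither $\mathcal M$ nor the $v_j$, and now $q_j=v_j$.

We have $|\zeta_1|\le1+1/\lambda$, $|q_1|-|q_2|\sim\lambda$ and $\lambda\le2m$. Lemma 5(b) gives
$$\max_k|z_k|\le1+O(1/\lambda). \tag{5.5}$$
By Gauss–Lucas, the critical points obey the same bound. For $j\ge2$ we have $|q_j|=o(\lambda)$, so
$$|w_j|^2\le|q_j|^2+o(|q_j|).$$
By (4.1), this implies $2|w_j|\le1+2d_j+o(1+|w_j|)$. Also $2\operatorname{Re}q_j=1+|q_j|^2-|w_j|^2$. Using (4.5) and (4.6), we conclude that
$$q_j=O(1),\quad\operatorname{Re}q_j\ge\tfrac12-o(1)\quad(j\ge2),\qquad |q_1|\asymp m. \tag{5.6}$$

Direct calculation gives
$$|\zeta_j|+\operatorname{Re}\zeta_j=\frac{|w_j|(|q_j|+b_j)+d_j}{|q_j|^2},\qquad(|q_j|+b_j)(|q_j|-b_j)=2d_j .$$
For $j\ge2$ we have $|q_j|-b_j\ge1-o(1)$, and so $|\zeta_j|+\operatorname{Re}\zeta_j\le Cd_j$. Lemma 5(c), the equality of centroids and (4.6) now give
$$X:=\sum_{k=1}^m(|z_k|+\operatorname{Re}z_k)=O(1). \tag{5.7}$$

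We next show that
$$u_k:=\frac1{1-z_k}=O(1)\qquad(1\le k\le m). \tag{5.8}$$
By (5.7), the disk $|z-1|\le1/2$ contains only $O(1)$ zeros. We may assume that their number is constant and that they converge. Every other zero satisfies $\operatorname{Re}u_k\ge\frac12-o(1)$ by (5.5), and hence $\operatorname{Re}(z-z_k)^{-1}\ge1/4$ for $|z-1|\le1/20$.

By (5.6), we can fix $\rho\in(0,1/20)$ so that $\zeta_1$ is the only critical point in $|z-1|\le\rho$, and so that the boundary circle avoids the limits of the nearby zeros. On this circle,
$$\operatorname{Re}(p'/p)\ge n/4-O(1)>0 .$$
By the argument principle, $p$ has exactly one zero inside it, namely $1$. This proves (5.8).

### 5.4. The other zeros coincide

From now on, sums over $k$ run from $1$ to $m$. Put
$$x=\frac1m\sum_k|z_k|,\qquad u_*=\frac1{1+x},\qquad W=\sum_k(|z_k|-x)^2,\qquad U=\sum_k|u_k-u_*|^2 .$$
Since $u_k-u_*=(z_k+x)u_ku_*$, estimates (5.5) and (5.8) give $U=O(m)$ and
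$$U\asymp\sum_k|z_k+x|^2=W+2xX. \tag{5.9}$$

We have
$$\prod_j(1-tq_j)=\frac d{dt}\Big(t\prod_k(1-tu_k)\Big).$$
Comparing coefficients and evaluating at $t=1/q_1$ gives
$$\sum q_j=2\sum u_k,\qquad\sum q_j^2=\Big(\sum u_k\Big)^2+3\sum u_k^2,\qquad\sum_k\frac1{q_1-u_k}=\frac n{q_1}.$$
Let $\nu=\frac1m\sum u_k$ and $T=\sum(u_k-\nu)^2$, so that $|T|\le U$. Expanding the third identity about $\nu$ gives
$$\frac n{q_1}=\frac m{q_1-\nu}+\frac T{(q_1-\nu)^3}+O(U/m^4).$$
Hence $q_1-n\nu=T/q_1+O(U/m^2)$, and so $q_1^2=n^2\nu^2+2T+O(U/m)$. The first two identities then yield
$$q_1=n\nu+O(U/m),\qquad\sum_{j\ge2}q_j=(m-1)\nu+O(U/m), \tag{5.10}$$
and $\sum_{j\ge2}q_j^2=T+(m-1)\nu^2+O(U/m)$. Since $|\nu-u_*|^2\le U/m$, it follows that
$$\sum_{j\ge2}(q_j-u_*)^2=\sum_k(u_k-u_*)^2+O(U/m). \tag{5.11}$$

Use the coupling
$$\pi_{10}=\frac mn,\qquad\pi_{1k}=\frac1{mn},\qquad\pi_{j0}=0,\qquad\pi_{jk}=\frac1m\qquad(j\ge2,\ k\ge1).$$
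Put $J=\sum_{j\ge2}(|q_j|-\operatorname{Re}q_j)$. By (2.1) and (5.10),
$$m\ge\frac{m+x}n|q_1|+x\sum_{j\ge2}|q_j|\ge(1+x)\sum_k\operatorname{Re}u_k+xJ-CU/m. \tag{5.12}$$
Write
$$\operatorname{Re}u_k=\frac1{1+|z_k|}+\delta_k,\qquad\text{where}\qquad
\delta_k=\frac{(1-|z_k|)(|z_k|+\operatorname{Re}z_k)|u_k|^2}{1+|z_k|}.$$
By (5.5), the negative parts of the $\delta_k$ sum to at most $o(1)X$. By uniform convexity of $1/(1+t)$ on $[0,2]$,
$$\sum_k\frac1{1+|z_k|}\ge\frac m{1+x}+\kappa W .$$
Substituting in (5.12) and using (5.9), we obtain
$$W+\sum_k|\delta_k|+xJ\le o(1)\,X. \tag{5.13}$$

We claim that $X$ is at most a constant times the left side of (5.13).

Suppose first that $x\le1/2$. If $|z_k|\le3/4$, then $|z_k|+\operatorname{Re}z_k\le C\delta_k$. Otherwise $(|z_k|-x)^2\ge1/16$. So $X\le C(W+\sum|\delta_k|)$.

Suppose now that $x>1/2$. The real part of the left side of (5.11) is at least $-\sum_{j\ge2}(\operatorname{Im}q_j)^2\ge-CJ$. The real part of the sum on the right is $2\sum(\operatorname{Re}u_k-u_*)^2-U$. Moreover,
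$$|\operatorname{Re}u_k-u_*|\le\big||z_k|-x\big|+|\delta_k|,$$
and the $\delta_k$ are bounded. Hence $U\le C(W+\sum|\delta_k|+J)$. Since $X\le CU$ by (5.9), the claim follows.

Thus (5.13) gives $X\le o(1)X$. Eventually $X=0$, and then $W=0$. So $z_k=-x$ for all $k\ge1$, and
$$p(z)=(z-1)(z+x)^{n-1}.$$
This is the second form in Theorem 1, and the proof is complete. ∎
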